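\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{Error estimates for the thresholding approximation of multiphase mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an error estimate for the thresholding scheme of Merriman, Bence and Osher, and for its extension by Esedo\=glu and Otto, in the presence of triple junctions. Nothing is assumed about the discrete solution. For the original scheme with time step $h$ and a regular planar network, the relative energy is $O(h^{1/2})$, which is optimal, and the $L^1$ error is $O(h^{1/4})$. For unequal surface tensions, and for double bubbles in $\R^3$, the $L^1$ error is $O(h^{1/8})$. The proof combines a discrete relative energy inequality with a sharp calibration inequality for the nonlocal energy of the scheme.
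\end{abstract}

\tableofcontents

\section{Introduction}

This paper is concerned with the error of the thresholding scheme for multiphase mean curvature flow. The unknown of the flow is a partition of $\R^d$, $d\ge2$, into phases $\Omega_1(t),\dots,\Omega_N(t)$. The interfaces $\Gamma_{ij}$, with unit normal $\nu_{ij}$, normal velocity $V_{ij}$ and mean curvature $H_{ij}$, obey
\begin{subequations}\label{mcf}
\begin{align}
&V_{ij}=H_{ij}&&\text{on }\Gamma_{ij},\\
&\sigma_{ij}\nu_{ij}+\sigma_{jk}\nu_{jk}+\sigma_{ki}\nu_{ki}=0&&\text{where the phases $i,j,k$ meet.}
\end{align}
\end{subequations}
As in \cite{FHLS}, the surface tensions are assumed to be of the form
\begin{equation}\label{sigma}
\sigma_{ij}=|q_i-q_j|\quad\text{with affinely independent points }q_1,\dots,q_N\in\R^{N-1}.
\end{equation}
This covers equal surface tensions. For $N=3$ it is the strict triangle inequality.

The thresholding scheme diffuses the indicator functions of the phases for a time $h$ and then gives each point to the dominant phase. It was introduced in \cite{MBO} to compute the motion of junctions, and extended to unequal surface tensions in \cite{EO}. With two phases it has a comparison principle and is well understood: see \cite{Ev,BG} for convergence and \cite{Is,SY} for rates. With three or more phases there is no comparison principle. Esedo\=glu and Otto \cite{EO} showed that the scheme is a minimizing movement for a nonlocal energy. Laux and Otto \cite{LO1,LO2} deduced convergence to a weak solution, under the hypothesis that the discrete energies converge to the energy of the limit. Hypotheses of this kind are also made in \cite{LL,Kr}. The hypothesis was verified in \cite{FL} for mean convex two-phase flows. None of these multiphase results gives a rate. As far as we know, the only available information on the size of the error at a junction is formal or numerical, starting with \cite{Ru}.

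We prove such an error estimate, with explicit exponents, up to the first change of topology. The method is the one by which Gallou\"et, Herbin, Maltese and Novotn\'y \cite{GHMN} obtained unconditional error estimates for the compressible Navier--Stokes equations. One derives from the scheme a relative energy inequality with arbitrary test functions, inserts the strong solution, bounds all residuals by quantities that the scheme itself controls, and applies Gronwall's lemma.

Here the strong solution enters through the gradient flow calibrations of Fischer, Hensel, Laux and Simon \cite{FHLS}. The bulk error and the algebra in Step 4 of Section \ref{sec:rel} are modelled on their sharp interface computation. The use of nonlinear phase indicators of a diffuse field comes from the work on the Allen--Cahn equation in \cite{FLS,FM}. In particular, Fischer and Marveggio \cite{FM} obtain the order $1/2$ in the interface width, which corresponds to our $h^{1/4}$. Their potentials are chosen so that the relative energy has a nonnegative density.

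For thresholding there is no such freedom. Each junction lowers the nonlocal energy below the interfacial area, and the relative energy does take negative values. A partition with many junctions, on many scales, could a priori make it much more negative than $-\sqrt h$. The $\Gamma$-convergence theorem of \cite{EO} gives no quantitative bound. The main new ingredient is Theorem \ref{thm:cal}, which gives the optimal one. It rests on two estimates for the amount of ``third phase'' seen at a given scale. This amount is bounded by the decay of the energy from one scale to the next. It is also bounded by the defect of the calibration at any much smaller scale, because a null Lagrangian counts the junctions.

The continuous problem is described in Section \ref{sec:cont}. The scheme and the main result, Theorem \ref{thm:main}, are stated in Section \ref{sec:scheme}. The proof takes up the remaining sections.
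\begin{itemize}
\item Section \ref{sec:est} contains estimates valid for every partition, including the first bound on the third phase.
\item Section \ref{sec:cal} contains the second bound and the coercivity of the relative energy.
\item In Section \ref{sec:exact} we derive from the scheme an energy inequality with a test field.
\item In Section \ref{sec:rel} we insert the strong solution, and in Section \ref{sec:end} we conclude.
\end{itemize}
Three auxiliary lemmas are proved in the Appendix (Section \ref{sec:app}).

\section{The continuous problem}\label{sec:cont}

Let $e_1,\dots,e_N$ be the canonical basis of $\R^N$. A \emph{partition} is a Borel map $\chi:\R^d\to\{e_1,\dots,e_N\}$ with $\chi-e_N\in L^1$. Its phases are the sets $A_k=\{\chi=e_k\}$. If they have finite perimeter, $P(\chi)$ denotes the sum over $i<j$ of $\sigma_{ij}$ times the area of $\partial^*A_i\cap\partial^*A_j$. We write $\cB(x,r)$ for open balls, and $(\nabla B)_{ab}=\partial_bB_a$.

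\begin{Definition}[Calibrated flow]\label{def:cal}
For $t\in[0,T]$, let $\bar\chi(t)$ be a partition whose phases coincide, up to null sets, with disjoint open sets $\Omega_k(t)$ of finite perimeter. Set
\[
\Gamma_{ij}(t)=\partial\Omega_i(t)\cap\partial\Omega_j(t),\qquad d_{ij}(x,t)=\min\{\dist(x,\Gamma_{ij}(t)),1\}.
\]
We call $\bar\chi$ a calibrated flow if there are vector fields $\xi_1,\dots,\xi_N$, Lipschitz in $(x,t)$, and $B$, continuous and uniformly Lipschitz in $x$, all vanishing outside a fixed ball, with the following properties. Here $\xi_{ij}=(\xi_i-\xi_j)/\sigma_{ij}$ for $i\neq j$, and $c,C>0$ are constants.
\begin{itemize}
\item[(a)] We have $|\xi_{ij}|\le1-c\,d_{ij}^2$ everywhere and $|\xi_{ij}|=1$ on $\Gamma_{ij}$. On $\partial^*\Omega_i\cap\partial^*\Omega_j$, the field $\xi_{ij}$ is the normal pointing from $\Omega_i$ to $\Omega_j$.
\item[(b)] Almost everywhere,
\begin{gather*}
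|\partial_t\xi_{ij}+(B\cdot\nabla)\xi_{ij}+(\nabla B)^T\xi_{ij}|+|B\cdot\xi_{ij}+\dv\xi_{ij}|\le Cd_{ij},\\
|\xi_{ij}\cdot(\partial_t\xi_{ij}+(B\cdot\nabla)\xi_{ij})|\le Cd_{ij}^2 .
\end{gather*}
\item[(c)] $\Omega_k(t)=X_t(\Omega_k(0))$, where $X_t$ is the flow map of $B$.
\item[(d)] $|\{\dist(\cdot,\partial\Omega_k(t))<s\}|\le Cs$ for $0<s\le1$.
\end{itemize}
\end{Definition}

We use the following known existence results.

\begin{Proposition}[Strong solutions are calibrated]\label{prop:exist}
Assume (\ref{sigma}). Fields satisfying (a) and (b) exist for every strong solution of (\ref{mcf}) given by a regular planar network with triple junctions \cite[Theorem 6]{FHLS}, and for every regular double bubble smoothly evolving by (\ref{mcf}) in $\R^3$ \cite[Theorem 3]{HL}. For planar networks with equal surface tensions, they can be taken of class $C^{1,1}$ \cite[Section 2]{FM}.
\end{Proposition}

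For these solutions (d) is clear, and (c) follows from (a) and (b). Indeed, $f=1-|\xi_{ij}|^2$ satisfies $|\partial_tf+B\cdot\nabla f|\le Cf$, so its zero set $\Gamma_{ij}$ is transported by $X_t$. By continuity in time, so are the phases.

From now on a calibrated flow is fixed. The letters $c,C$, and the constants implicit in $\lesssim$ and $O(\cdot)$, depend only on $d,N,\sigma,T$ and on this flow with its fields. We put $c_0=2/\sqrt\pi$ and
\[
L(\chi,t)=c_0\sum_k\int\chi_k\dv\xi_k(\cdot,t)\,dx .
\]
Then $|L|\le C$, and $L(\bar\chi(t),t)=c_0P(\bar\chi(t))$ by (a).

Let $\vartheta_k(\cdot,0)$ be the signed distance to $\partial\Omega_k(0)$, negative in $\Omega_k(0)$ and truncated at $\pm1$. Define $\vartheta_k(X_t(x),t)=\vartheta_k(x,0)$. The maps $X_t$ are uniformly bi-Lipschitz. Hence $\vartheta_k$ is Lipschitz in $(x,t)$, and $|\vartheta_k|$ is comparable to $\min\{\dist(\cdot,\partial\Omega_k(t)),1\}$. The bulk error is
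\[
F(\chi,t)=c_0\sum_k\int(\chi_k-\bar\chi_k(t))\vartheta_k(t)\,dx=c_0\sum_k\int|\chi_k-\bar\chi_k(t)|\,|\vartheta_k(t)|\,dx .
\]

\section{The numerical scheme}\label{sec:scheme}

\subsection{The nonlocal energy}

For $a,b\in\R^N$ let $\sigma(a,b)=\sum_{i,j}\sigma_{ij}a_ib_j$. By (\ref{sigma}), the $\sigma_{ij}$ satisfy the strict triangle inequality. By Schoenberg's theorem \cite{Sch}, $\langle a,b\rangle_\sigma=-\sigma(a,b)$ is a scalar product on $\mathbb V=\{a:\sum_ka_k=0\}$. Note that $|e_i-e_j|_\sigma^2=2\sigma_{ij}$.

Let $\gamma_r$ be the centred Gaussian density with covariance $r^2\,\mathrm{Id}$. Then $K_r=\gamma_r*\gamma_r$ is the heat kernel at time $r^2$. The energy of \cite{EO} is
\[
E_r(\chi)=\frac1r\iint K_r(x-y)\,\sigma(\chi(x),\chi(y))\,dx\,dy=\frac1r\int\sigma(u,u)\,dx,\qquad u=\gamma_r*\chi .
\]
Slicing along lines and using the triangle inequality gives $E_r(\chi)\le c_0P(\chi)$ for partitions of finite perimeter.

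\subsection{Discrete equations}

Let $h>0$, $t_n=nh$ and $\eps=\sqrt h$. Given a partition $\chi^0$, the scheme reads
\begin{equation}\label{scheme}
\chi^n(x)=e_i,\quad\text{where $i$ minimizes }\ \sum_j\sigma_{ij}\,(K_\eps*\chi_j^{n-1})(x).
\end{equation}
Ties are broken in any Borel way. For equal surface tensions this is the scheme of \cite{MBO}. Since $K_\eps*\chi^{n-1}\to e_N$ at infinity, each $\chi^n$ is a partition.

\subsection{Main result: error estimate}

The discrete relative energy is
\[
\cE(\chi,t)=E_\eps(\chi)-L(\chi,t)+F(\chi,t),\qquad \cE^n=\cE(\chi^n,t_n).
\]

\begin{Theorem}[Error estimate]\label{thm:main}
Assume (\ref{sigma}) and let $\bar\chi$ be a calibrated flow on $[0,T]$. Let $\alpha=1/2$ if $\nabla B$ is uniformly Lipschitz in $x$, and $\alpha=1/4$ otherwise. There are $h_0,C>0$ such that, for $h\le h_0$, every solution of (\ref{scheme}) with $\cE^0\le1$ satisfies, for all $t_n\le T$,
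\begin{equation}\label{main}
|\cE^n|+\|\chi^n-\bar\chi(t_n)\|_{L^1(\R^d)}^2+|E_\eps(\chi^n)-c_0P(\bar\chi(t_n))|^2\le C\big((\cE^0)_++h^{\alpha}\big).
\end{equation}
\end{Theorem}

If $\chi^0=\bar\chi(0)$, then $\cE^0=E_\eps(\chi^0)-c_0P(\chi^0)\le0$. Proposition \ref{prop:exist} therefore gives the following.

\begin{Corollary}\label{cor:main}
Let $\chi^0=\bar\chi(0)$. For a regular planar network with equal surface tensions,
\[
\max_{t_n\le T}\|\chi^n-\bar\chi(t_n)\|_{L^1}\le Ch^{1/4}.
\]
For regular planar networks with any surface tensions (\ref{sigma}), and for regular double bubbles in $\R^3$, the same bound holds with $h^{1/8}$.
\end{Corollary}

The lower bound on $\cE^n$ comes from a static inequality.

\begin{Theorem}[Calibration inequality]\label{thm:cal}
For every partition $\chi$, every $t\in[0,T]$ and every $r>0$,
\[
E_r(\chi)\ge L(\chi,t)-Cr .
\]
\end{Theorem}

\begin{Remark}\label{rem}\rm\
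\begin{enumerate}
\item No regularity, topology or energy convergence is assumed for the discrete solution. The estimate (\ref{main}) proves the hypothesis of \cite{LO1} on $[0,T]$, with a rate.
\item The order $r$ in Theorem \ref{thm:cal} is optimal for planar networks with a triple junction, and so is the order $h^{1/2}$ for $|\cE^n|$. Indeed, near the junction, property (M2) below gives $|M_r|\ge cr^2$ for $\chi=\bar\chi(t)$ and small $r$. Lemma \ref{lem:minor} then yields $E_{2r}(\bar\chi(t))\le L(\bar\chi(t),t)-cr$. In particular $\cE^0\le-c\sqrt h$ for $\chi^0=\bar\chi(0)$.
\item We do not claim that the exponents in Corollary \ref{cor:main} are optimal. The formal analysis of \cite{Ru} suggests an $L^1$ error of order $h^{1/2}$, which we do not prove.
\end{enumerate}
\end{Remark}

\section{Estimates independent of the time step}\label{sec:est}

In this section and the next, $\chi$ is an arbitrary partition and the time $t$ is fixed and omitted. We write $E_r=E_r(\chi)$, $L=L(\chi,t)$ and $u=\gamma_r*\chi$. Since $\gamma_r+r|\nabla\gamma_r|\lesssim K_r$,
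\begin{equation}\label{basic}
\int\big(|u-\chi|+r|\nabla u|\big)\,dx\lesssim rE_r .
\end{equation}

\subsection{The third phase}

We measure the presence of a third phase at scale $r$ by
\begin{equation}\label{Theta}
\Theta_r(x)=\min_{i\ne j}\sum_{k\ne i,j}(\gamma_{2r}*\chi_k)(x).
\end{equation}
We also introduce the set of points whose own phase is locally in the minority,
\[
M_r=\bigcup_k\{x\in A_k:\ (K_r*\chi_k)(x)<2/5\}.
\]
There are constants $c_1,C_1,\lambda>0$ with the following two properties.
\begin{itemize}
\item[(M1)] If $x\in A_k\setminus M_r$, then $|A_k\cap\cB(x,C_1r)|\ge c_1r^d$. In particular $u_k(x)\ge c$.
\item[(M2)] For every $x$, the set $\cB(x,\lambda r)\setminus M_r$ meets at most two phases.
\end{itemize}
For (M1), take $C_1$ so that $K_r$ has mass at most $1/5$ outside $\cB(0,C_1r)$. For (M2), take $\lambda$ so that each $K_r*\chi_k$ varies by at most $1/20$ on $\cB(x,\lambda r)$. Three phases would then give $\sum_k(K_r*\chi_k)(x)\ge21/20$, whereas this sum equals $1$.

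The next lemma quantifies the monotonicity $E_{2r}\le E_r$ found in \cite{EO}.

\begin{Lemma}\label{lem:minor}
We have $|M_r|\lesssim r(E_r-E_{2r})$.
\end{Lemma}

\begin{proof}
Write $\chi=\chi(x)$ and $\chi^\pm=\chi(x\pm z)$. A change of variables gives
\[
E_r-E_{2r}=\frac1{2r}\iint K_r(z)\big[\sigma(\chi^-,\chi)+\sigma(\chi,\chi^+)-\sigma(\chi^-,\chi^+)\big]\,dz\,dx .
\]
The bracket is nonnegative. By the strict triangle inequality, it is at least $c$ when $\chi\notin\{\chi^-,\chi^+\}$. For $x\in M_r$, this happens on a set of $z$ of $K_r$-mass at least $1-2\cdot\frac25$.
\end{proof}

\begin{Lemma}[Covering lemma]\label{lem:cover}
Let $\rho>0$ and $\rho_j=2^j\rho$. Let $S_j,Y_j$, $j\ge0$, be measurable sets and $c_2,C_2,\lambda_2>0$ constants such that:
\begin{itemize}
\item[(i)] if $y\in A_k\setminus S_0$, then $|A_k\cap\cB(y,C_2\rho)|\ge c_2\rho^d$;
\item[(ii)] if $\cB(x,\lambda_2\rho_j)\setminus S_j$ meets three phases, then $x\in Y_j$.
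\end{itemize}
Then $\int\Theta_\rho\le C(c_2,C_2,\lambda_2)\sum_{j\ge0}8^{-j}(|S_j|+|Y_j|)$.
\end{Lemma}

\begin{proof}
Fix $x$. Let $\ell\in[0,\infty]$ be the infimum of the numbers $l$ such that $\cB(x,l\rho)\setminus S_0$ meets three phases. Then $\cB(x,\ell\rho)\setminus S_0$ meets at most two phases, so
\[
\Theta_\rho(x)\le(\gamma_{2\rho}*1_{S_0})(x)+Ce^{-\ell^2/16}.
\]
If $\ell<\infty$, let $j\ge0$ be minimal with $\lambda_22^j\ge\ell+1+C_2$. Then $e^{-\ell^2/16}\lesssim2^{-j(d+3)}$. By (i), three phases have measure at least $c_2\rho^d$ each in $\cB(x,\lambda_2\rho_j)$. By (ii), either $x\in Y_j$, or the part of one of these phases in this ball is contained in $S_j$. In all cases,
\[
\Theta_\rho(x)\lesssim(\gamma_{2\rho}*1_{S_0})(x)+\sum_{j\ge0}2^{-j(d+3)}\big(1_{Y_j}(x)+\rho^{-d}|S_j\cap\cB(x,\lambda_2\rho_j)|\big).
\]
It remains to integrate in $x$.
\end{proof}

By (M1) and (M2), we may take $\rho=r$, $S_j=M_{2^jr}$ and $Y_j=\emptyset$. With Lemma \ref{lem:minor} we obtain the first bound on the third phase:
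\begin{equation}\label{first}
\frac1r\Big(\int\Theta_r+|M_r|\Big)\lesssim\cN_r:=\sum_{j\ge0}4^{-j}\big(E_{2^jr}-E_{2^{j+1}r}\big).
\end{equation}

\subsection{Pointwise reduction to two phases}\label{sec:red}

Let $I$ be the Gaussian isoperimetric profile and $g(s)=2s(1-s)/I(s)$; see Lemma \ref{lem:gauss}. Set
\[
G(s)=\int_0^sg,\qquad v_k=G(u_k).
\]
The function $G$ is Lipschitz and strictly increasing, and $G(1)=c_0$.

At each point $x$, select measurably a pair $(i,j)$ which attains the minimum in (\ref{Theta}), ordered so that $u_i\le u_j$. Put
\[
s=u_i,\qquad \mu=\frac{2s(1-s)}r,\qquad \nu=-\frac{r\nabla u_i}{I(s)}\quad(\nu=0\text{ if }s=0).
\]
Lemma \ref{lem:gauss} gives $|\nu|\le1$. We think of $\mu$ as the density of the interface between $i$ and $j$, and of $\nu$ as its normal. Accordingly, we set $\mu_{ij}=\mu_{ji}=\mu$ and $\nu_{ij}=-\nu_{ji}=\nu$, and we set $\mu_{kl}=0$, $\nu_{kl}=0$ for all other pairs. Since $\gamma_r+r|\nabla\gamma_r|\lesssim\gamma_{2r}$,
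\begin{equation}\label{two}
u=se_i+(1-s)e_j+O(\Theta_r),\qquad r\nabla u=-I(s)(e_i-e_j)\otimes\nu+O(\Theta_r).
\end{equation}

The \emph{defect density} and the \emph{defect} are
\[
D=\mu(1-\nu\cdot\xi_{ij})+\frac{\Theta_r+1_{M_r}}r,\qquad\cD_r=\int D\,dx .
\]
Because $|\nu|\le1$, we have for all $k\ne l$
\begin{equation}\label{tilt}
\mu_{kl}\big(|\nu_{kl}-\xi_{kl}|^2+1-|\xi_{kl}|^2\big)\le2D .
\end{equation}

\begin{Lemma}\label{lem:point}
We have $\int(\mu+|\nabla v|)\lesssim E_r$ and, pointwise,
\begin{gather}
\sigma(u,u)=r\sigma_{ij}\mu+O(\Theta_r),\qquad\nabla v_k=-\sum_{l\ne k}\mu_{kl}\nu_{kl}+O(\Theta_r/r),\label{gradv}\\
|v-c_0\chi|\lesssim r(\mu+D).\label{vchi}
\end{gather}
Moreover,
\begin{equation}\label{EL}
E_r-L=\int\sigma_{ij}\,\mu\,(1-\nu\cdot\xi_{ij})\,dx+O\Big(\frac1r\int\Theta_r+rE_r\Big).
\end{equation}
\end{Lemma}

\begin{proof}
The integral bound follows from (\ref{basic}) and from $u_k(1-u_k)\lesssim\sigma(u,u)$. The first formula in (\ref{gradv}) follows from (\ref{two}). So does the second one for $k\ne j$, since $g$ is bounded.

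For $k=j$, note that $g(u_j)=g(1-u_j)$, that $s\le1-u_j\le1-s$, and that $1-u_j-s\lesssim\Theta_r$. On $[s,1-s]$ we have $|g'|\lesssim1/I(s)$. Hence $|g(u_j)-g(s)|\,I(s)\lesssim\Theta_r$, and the formula follows.

If $x\in A_k\setminus M_r$, then (M1) gives $|u-\chi|\lesssim u_k(1-u_k)\lesssim\sigma(u,u)$. If $x\in M_r$, then $rD\ge1$. As $|v-c_0\chi|\lesssim|u-\chi|$, this proves (\ref{vchi}).

Finally, (\ref{gradv}) yields
\begin{equation}\label{dens}
\frac1r\sigma(u,u)+\sum_k\xi_k\cdot\nabla v_k=\sigma_{ij}\mu(1-\nu\cdot\xi_{ij})+O(\Theta_r/r).
\end{equation}
An integration by parts and (\ref{basic}) give $\sum_k\int\xi_k\cdot\nabla v_k=-L+O(rE_r)$. This proves (\ref{EL}).
\end{proof}

\section{Coercivity of the relative energy}\label{sec:cal}

The second bound on the third phase compares two scales. It is essential that its constant does not depend on their ratio.

\begin{Lemma}[Counting the junctions]\label{lem:count}
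There is an integer $J_0\ge1$ such that, for all $r>0$ and all $\rho=2^mr$ with $m\ge J_0$,
\[
\frac1\rho\int\Theta_\rho\lesssim\cD_r+\rho E_r .
\]
\end{Lemma}

\begin{proof}
The functions $v,\mu,\nu,D$ refer to the scale $r$. Let $\eta>0$ be a small constant, fixed in Step 2. For $R=2^mr$ with $m\ge J_0$, define
\begin{align*}
S_R&=\textstyle\bigcup_k\{y\in A_k:\ |A_k\cap\cB(y,R)|<\eta R^d\},\\
Y_R&=\{x:\ \text{three phases have measure at least $\eta R^d$ each in }\cB(x,2R)\}.
\end{align*}
The sets $S_{2^j\rho}$ and $Y_{2^j\rho}$ satisfy the hypotheses of Lemma \ref{lem:cover}, with $c_2=\eta$ and $C_2=\lambda_2=1$. It therefore suffices to prove
\begin{equation}\label{SY}
|S_R|+|Y_R|\lesssim R\,\cD_r+R^2E_r .
\end{equation}
At a point of $S_R\cup Y_R$, the phases other than its own occupy a fixed fraction of the ball of radius $2R$ around it. Hence $|S_R|+|Y_R|\lesssim RE_R\le RE_r$. We may thus assume $R\le R_0$, for a small constant $R_0\le 1$.

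\medskip\noindent
\textbf{Step 1:} \textit{Nondegeneracy of the calibration.}
By Definition \ref{def:cal}(a), $|\xi_{kl}(x)|=1$ if and only if $x\in\partial\Omega_k\cap\partial\Omega_l$. So the points $\xi_k(x)$, for those $k$ with $x\in\partial\Omega_k$, have mutual distances $\sigma_{kl}$. By (\ref{sigma}) they are affinely independent. Thus, for fixed $k$, the unit vectors among the $\xi_{kl}(x)$, $l\neq k$, are linearly independent.

The values of $(\xi_1,\dots,\xi_N)$ on $\R^d\times[0,T]$ form a compact set. Hence there is $\kappa>0$ such that, for all $x$, $t$ and $k$,
\begin{equation}\label{gram}
\text{any subfamily of the $\xi_{kl}(x)$ with $|\xi_{kl}(x)|\ge1-\kappa$ has Gram determinant $\ge\kappa$.}
\end{equation}

\medskip\noindent
\textbf{Step 2:} \textit{The set $S_R$.}
Let $y\in(A_k\cap S_R)\setminus M_r$. By (\ref{gram}), there is a unit vector whose scalar product is at most $-c$ with every $\xi_{kl}(y)$ of length at least $1-\kappa$. The fields are Lipschitz. So, if $R_0$ is small, there is a truncated cone $\mathcal C\subset\cB(0,R/2)$ with $|\mathcal C|\ge cR^d$ and the following property. For $z\in\mathcal C$ and $l\ne k$, at every point of $\cB(y,R)$,
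\[
z\cdot\xi_{kl}\le-c|z|\qquad\text{or}\qquad|\xi_{kl}|\le1-\kappa/2 .
\]
In either case, $z\cdot\nu_{kl}>0$ implies $\mu_{kl}\lesssim D$, by (\ref{tilt}). Then (\ref{gradv}) gives
\[
-z\cdot\nabla v_k\le CRD\quad\text{on }\cB(y,R),\text{ for all }z\in\mathcal C .
\]

By (M1), $v_k(y)\ge c$. On the other hand, $v_k\lesssim u_k$ and $y\in S_R$, so
\[
\int_{\cB(y,R/2)}v_k\lesssim\big(\eta+e^{-R^2/(16r^2)}\big)R^d .
\]
Fix $\eta$ small and take $J_0$ large. Then the mean of $v_k(y+z)$ over $z\in\mathcal C$ is at most $v_k(y)/2$. Integrating along segments, we get
\[
1\lesssim R^{1-d}\int_{\cB(0,R)}\int_0^1D(y+\theta z)\,d\theta\,dz .
\]
We integrate in $y$ and use $|M_r|\le r\cD_r$. This gives $|S_R|\lesssim R\,\cD_r$.

\medskip\noindent
\textbf{Step 3:} \textit{Two transversal interfaces near each point of $Y_R$.}
Fix a smooth probability density $\varphi$, supported in $\cB(0,3)$ and bounded below on $\cB(0,2)$. In this proof, a bar denotes convolution with $\varphi_R=R^{-d}\varphi(\cdot/R)$. By (\ref{gradv}) and (\ref{dens}), $\sigma_{ij}\mu=-\sum_k\xi_k\cdot\nabla v_k+O(D)$. Convolving and integrating by parts, we find $\bar\mu\lesssim R^{-1}+\bar D$.

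Let $Z=\{\bar D\le\eta'/R\}$, with a small constant $\eta'\le1$ fixed below. Then
\begin{equation}\label{Z}
|\R^d\setminus Z|\le R\,\cD_r/\eta',\qquad\bar\mu\lesssim1/R\ \text{ on }Z .
\end{equation}

Let $x\in Y_R\cap Z$ and $Q=\cB(x,2R)$. Call a phase large if it has measure at least $\eta R^d$ in $Q$. Let $\mathcal S$ be a set of phases that contains one large phase and omits another. By (\ref{vchi}) and (\ref{Z}), $\int_Q|v-c_0\chi|\lesssim2^{-J_0}R^d$. If $J_0$ is large, the $L^1(Q)$ distance from $\sum_{k\in\mathcal S}v_k$ to the constants is therefore at least $cR^d$. Poincar\'e's inequality and (\ref{gradv}) give
\[
\frac1R\lesssim\sum_{k\in\mathcal S,\ l\notin\mathcal S}\bar\mu_{kl}(x)+\bar D(x).
\]
For small $\eta'$ we get $k\in\mathcal S$ and $l\notin\mathcal S$ with $\bar\mu_{kl}(x)\ge c_3/R$, where $c_3$ does not depend on $\eta'$.

Consider the graph on the phases whose edges are the pairs with $\bar\mu_{kl}(x)\ge c_3/R$. We have just shown that all large phases lie in one component. This component has at least three vertices, so some $k$ has two distinct neighbours $l,l'$. By (\ref{tilt}),
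\[
1-|\xi_{kl}(x)|^2\lesssim\bar D(x)/\bar\mu_{kl}(x)+R\lesssim\eta'+R_0,
\]
and likewise for $l'$. If $\eta'$ and $R_0$ are small, (\ref{gram}) applies. Hence
\begin{equation}\label{wedge}
\bar\mu_{kl}\,\bar\mu_{kl'}\,|\xi_{kl}\wedge\xi_{kl'}|^2\ge cR^{-2}\quad\text{at }x .
\end{equation}

\medskip\noindent
\textbf{Step 4:} \textit{A null Lagrangian.}
Let $\mathbb A=-\sum_k\xi_k\otimes\nabla\bar v_k$ and $q(\mathbb A)=(\tr\mathbb A)^2-\tr(\mathbb A^2)$. In coordinates,
\[
q(\mathbb A)=\sum_{k,l}\sum_{a,b}(\xi_k^a\xi_l^b-\xi_k^b\xi_l^a)\,\partial_a\bar v_k\,\partial_b\bar v_l .
\]
The coefficients are Lipschitz, compactly supported and antisymmetric in $(a,b)$. One integration by parts therefore gives
\begin{equation}\label{null}
\Big|\int q(\mathbb A)\,dx\Big|\lesssim\int|\nabla\bar v|\lesssim E_r .
\end{equation}

We now bound $q(\mathbb A)$ from below. Outside $Z$ we use $|\mathbb A|\lesssim1/R$, which gives $q(\mathbb A)\ge-C\bar D/R$.

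Let $x\in Z$, and let $p,p'$ run over the pairs $(k,l)$ with $k<l$. By (\ref{gradv}), $\mathbb A=\sum_p\sigma_p\,\xi_p\otimes\overline{\mu_p\nu_p}+O(\bar D)$. With (\ref{Z}) it follows that
\[
q(\mathbb A)=\sum_{p,p'}\sigma_p\sigma_{p'}\,(\xi_p\wedge\xi_{p'})\cdot\big(\overline{\mu_p\nu_p}\wedge\overline{\mu_{p'}\nu_{p'}}\big)+O(\bar D/R).
\]
For vectors $n,n'$ of length at most one,
\[
(\xi_p\wedge\xi_{p'})\cdot(n\wedge n')\ge\tfrac12|\xi_p\wedge\xi_{p'}|^2-|n-\xi_p|^2-|n'-\xi_{p'}|^2 .
\]
We apply this with $\xi_p,\xi_{p'}$ evaluated at $x$, with $n=\nu_p(y)$ and $n'=\nu_{p'}(y')$, and integrate against $\varphi_R(x-y)\varphi_R(x-y')\mu_p(y)\mu_{p'}(y')$. By (\ref{tilt}),
\[
\mu_p(y)|\nu_p(y)-\xi_p(x)|^2\lesssim D(y)+R^2\mu(y)\quad\text{for }|y-x|\le3R .
\]
Using (\ref{Z}) and (\ref{wedge}), we conclude that, on all of $\R^d$,
\[
q(\mathbb A)\ge cR^{-2}1_{Y_R\cap Z}-C\bar D/R-CR\bar\mu .
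\]
By (\ref{null}), $|Y_R\cap Z|\lesssim R\,\cD_r+R^2E_r$. Together with (\ref{Z}) and Step 2, this proves (\ref{SY}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cal}]
Let $r_m=2^mr$ and $\beta_m=L-E_{r_m}$. The sequence $(\beta_m)$ is nondecreasing and bounded above by $L$. We may assume $\beta_0>0$. Then all $\beta_m$ are positive, and $E_{r_m}\le L\le C$.

Identity (\ref{EL}) at the scale $r_k$, together with (\ref{first}), gives $\cD_{r_k}\lesssim\cN_{r_k}+r_k$. The same identity at the scale $r_m$ gives $\beta_m\lesssim r_m^{-1}\int\Theta_{r_m}+r_m$. By Lemma \ref{lem:count},
\[
\beta_m\le C(\cN_{r_k}+r_m)\qquad\text{for }0\le k\le m-J_0 .
\]

Let $J\ge1$ and $m\ge J+J_0$. We average this inequality over the $J$ indices $k$ with $m-J_0-J<k\le m-J_0$. Since $\cN_{r_k}=\sum_j4^{-j}(\beta_{k+j+1}-\beta_{k+j})$, the sum over $k$ telescopes, and
\[
\beta_m\le\frac CJ\sum_{j\ge0}4^{-j}\beta_{m+j}+Cr_m .
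\]
Here $C$ does not depend on $J$. The number $\beta_*=\sup_{m\ge J+J_0}\beta_m/r_m$ is finite and satisfies $\beta_*\le(2C/J)\beta_*+C$. We fix $J\ge4C$ and obtain $\beta_*\le2C$. Hence $\beta_0\le\beta_{J+J_0}\le2^{J+J_0+1}Cr$.
\end{proof}

\begin{Corollary}[Coercivity]\label{cor:coer}
For every partition and every $r>0$,
\[
\cD_r\lesssim(E_r-L)_++r(1+E_r).
\]
\end{Corollary}

\begin{proof}
By (\ref{EL}) and (\ref{first}), $\cD_r\lesssim(E_r-L)_++\cN_r+rE_r$. Theorem \ref{thm:cal} gives $E_{2^jr}-E_{2^{j+1}r}\le E_r-L+C2^{j+1}r$. Therefore $\cN_r\lesssim(E_r-L)_++r$.
\end{proof}

\section{An energy inequality with a test field for the discrete problem}\label{sec:exact}

Let $(\chi^n)$ solve (\ref{scheme}) and put $u^n=\gamma_\eps*\chi^n$. We denote by $\langle\nabla u,\nabla u\rangle_\sigma$ the $d\times d$ matrix with entries $\langle\partial_au,\partial_bu\rangle_\sigma$.

\begin{Lemma}\label{lem:energy}
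Let $B$ be any smooth, compactly supported vector field with $\|B\|_{W^{1,\infty}}\le C$, and let $\Lambda=1+\|\nabla^2B\|_\infty$. Write $u=u^{n-1}$ and $w=u^n-u^{n-1}$. Then, for $h\le h_0$,
\begin{multline}\label{energy}
E_\eps(\chi^n)-E_\eps(\chi^{n-1})+\frac1\eps\int|w|_\sigma^2\\
\le\frac h\eps\int\Big(\sigma(u,u)\dv B+\eps^2(B\otimes B-2\nabla B):\langle\nabla u,\nabla u\rangle_\sigma\Big)+Ch\eps\Lambda E_\eps(\chi^{n-1}).
\end{multline}
\end{Lemma}

\begin{proof}
Write $\chi=\chi^{n-1}$, $K=K_\eps$ and $\sigma_{xy}=\sigma(\chi(x),\chi(y))\ge0$.

\medskip\noindent
\textbf{Step 1:} \textit{The exact inequality.}
The map $f=\mathrm{id}+hB$ is a diffeomorphism. By (\ref{scheme}), $\sigma(\chi^n,K*\chi)\le\sigma(\chi\circ f^{-1},K*\chi)$ pointwise. The integral of the left side is $\int\sigma(u^n,u)$, and $2\sigma(u^n,u)=\sigma(u^n,u^n)+\sigma(u,u)+|w|_\sigma^2$. Changing variables on the right side, we get
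\begin{equation}\label{exact}
E_\eps(\chi^n)+E_\eps(\chi)+\frac1\eps\int|w|^2_\sigma\le\frac2\eps\iint K(x-y+hB(x))\det\nabla f(x)\,\sigma_{xy}\,dx\,dy .
\end{equation}
For $B=0$ this is the energy inequality of \cite{EO}:
\begin{equation}\label{decay}
E_\eps(\chi^n)+\frac1\eps\int|w|_\sigma^2\le E_\eps(\chi^{n-1}).
\end{equation}

\medskip\noindent
\textbf{Step 2:} \textit{Expansion of the kernel.}
Let $z=x-y$. By Taylor's formula and $h=\eps^2$, the kernel in (\ref{exact}) equals
\[
K+h\Big(B\cdot\nabla K+K\dv B+\frac{\eps^2}2B\otimes B:\nabla^2K\Big)+O(h\eps K_{2\eps}),
\]
where $B$ is evaluated at $x$ and the Gaussians at $z$. Since $\sigma_{xy}$ is symmetric and $\nabla K$ is odd, we may replace $B\cdot\nabla K$ under the integral by
\[
\tfrac12(B(x)-B(y))\cdot\nabla K=-\eps^2\nabla B(x):\nabla^2K-\tfrac12K\dv B(x)+O(\eps\Lambda K_{2\eps}).
\]
Here we used $z\otimes\nabla K=-2\eps^2\nabla^2K-K\,\mathrm{Id}$. The kernel thus becomes
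\[
K+\frac h2\Big(K\dv B+\eps^2(B\otimes B-2\nabla B):\nabla^2K\Big)+O(h\eps\Lambda K_{2\eps}).
\]

\medskip\noindent
\textbf{Step 3:} \textit{Return to $u$.}
Let $m$ be a bounded Lipschitz function. Write each factor $u$ below as a convolution, and freeze $m$ at one of the two integration variables. Since $(1+|z|/\eps)(\gamma_\eps+\eps|\nabla\gamma_\eps|)\lesssim\gamma_{2\eps}$ and $\gamma_{2\eps}*\gamma_{2\eps}=K_{2\eps}$, the identities
\begin{align*}
\int m\,\sigma(u,u)&=\iint m(x)K(x-y)\sigma_{xy},\\
\eps^2\int m\,\langle\partial_au,\partial_bu\rangle_\sigma&=\eps^2\iint m(x)\partial_a\partial_bK(x-y)\sigma_{xy}
\end{align*}
hold up to errors $O\big(\eps\operatorname{Lip}(m)\iint K_{2\eps}\sigma_{xy}\big)$. Finally, $\iint K_{2\eps}\sigma_{xy}=2\eps E_{2\eps}(\chi)\le2\eps E_\eps(\chi)$. Inserting all this in (\ref{exact}) gives (\ref{energy}).
\end{proof}

\section{Approximate relative energy inequality for the discrete problem}\label{sec:rel}

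We now work under the assumptions of Theorem \ref{thm:main}. Since $\cE^0\le1$ and $F\ge0$, inequality (\ref{decay}) gives $E_\eps(\chi^n)\le C$ for all $n$. Let $F^n=F(\chi^n,t_n)$, and let $\cD^n$ be the defect of $\chi^n$ at the scale $\eps$ with respect to $\xi(t_n)$.

For $\delta\in[\eps,1]$, and with the mollifier $\varphi$ of Section \ref{sec:cal}, the test functions are
\begin{equation}\label{tests}
\begin{gathered}
\xi_k^n=\varphi_\delta*\xi_k(t_n),\qquad\dot\xi_k^n=\frac{\xi_k^n-\xi_k^{n-1}}h,\qquad B^n=\frac1h\int_{t_{n-1}}^{t_n}\varphi_\delta*B(t)\,dt,\\
b_k^n=\dv\xi_k^n-\vartheta_k(t_n).
\end{gathered}
\end{equation}
All of them are uniformly bounded, and so are $\nabla\xi_k^n$ and $\nabla B^n$. For a family $(y_k)$ of numbers or vectors we write $y_{ij}=(y_i-y_j)/\sigma_{ij}$. We put $\Lambda=1+\max_n\|\nabla^2B^n\|_\infty$.

With the phase indicator $\Psi$ of Lemma \ref{lem:Psi}, define
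\[
\cH^n=E_\eps(\chi^n)-\sum_k\int\Psi_k(u^n)\dv\xi_k^n+\sum_k\int\big(\Psi_k(u^n)-c_0\bar\chi_k(t_n)\big)\vartheta_k(t_n).
\]

\begin{Lemma}[Relative energy inequality]\label{lem:rel}
We have $|\cH^n-\cE^n|\lesssim\delta$ and
\[
\cH^n-\cH^{n-1}\le Ch\big(\cD^{n-1}+F^{n-1}+\delta+\eps\Lambda\big).
\]
\end{Lemma}

\begin{proof}
Since $\Psi$ is Lipschitz and $\Psi(e_k)=c_0e_k$, (\ref{basic}) gives
\begin{equation}\label{Psibasic}
\int|\Psi(u^n)-c_0\chi^n|\lesssim\eps,\qquad\int|\nabla\Psi(u^n)|\lesssim1 .
\end{equation}
The first claim follows from this and from $|\xi_k^n-\xi_k(t_n)|\lesssim\delta$, after an integration by parts.

For the second claim, write $u=u^{n-1}$ and $w=u^n-u$, and drop the index $n$ from $\dot\xi_k^n$ and $b^n$. Then $\cH^n-\cH^{n-1}=T_1+T_2+T_3+T_4$, with
\begin{align*}
T_1&=E_\eps(\chi^n)-E_\eps(\chi^{n-1}),&
T_2&=-\int b\cdot\big(\Psi(u+w)-\Psi(u)\big),\\
T_3&=h\sum_k\int\dot\xi_k\cdot\nabla\Psi_k(u),&
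T_4&=\sum_k\Big[\int\big(\Psi_k(u)-c_0\bar\chi_k(t)\big)\vartheta_k(t)\Big]_{t=t_{n-1}}^{t=t_n}.
\end{align*}
We estimate $T_1$ by Lemma \ref{lem:energy} with the field $B^n$. This leaves the dissipation $\eps^{-1}\int|w|_\sigma^2$ at our disposal.

\medskip\noindent
\textbf{Step 1:} \textit{Term $T_2$.}
Define $\zeta(x)\in\mathbb V$ by $\langle\zeta,a\rangle_\sigma=b\cdot\Psi'(u)a$ for all $a\in\mathbb V$. Let
\[
\mathrm{Rem}=|\Psi(u+w)-\Psi(u)-\Psi'(u)w|,\qquad y=|w+\tfrac\eps2\zeta|_\sigma .
\]
Completing the square,
\[
T_2-\frac1\eps\int|w|_\sigma^2\le\int\Big(\frac\eps4|\zeta|_\sigma^2-\frac{y^2}\eps+C\,\mathrm{Rem}\Big).
\]
Let $\tau=1-\max_ku_k\lesssim|u-\chi^{n-1}|$. By Lemma \ref{lem:Psi}, $|\zeta|_\sigma\lesssim\tau^{3/4}$ and $\mathrm{Rem}\lesssim\min\{|w|^{7/4},|w|^2\tau^{-1/4}\}$.

Where $y\le\eps|\zeta|_\sigma$, we have $|w|\lesssim\eps\tau^{3/4}$, and so $\mathrm{Rem}\lesssim\eps^2\tau$. Elsewhere $y$ and $|w|$ are comparable, and so
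\[
C\,\mathrm{Rem}\le C'y^{7/4}\le y^2/\eps+C''\eps^3|w| .
\]
Now $\int\tau\lesssim\eps$ by (\ref{basic}). By (\ref{basic}) and (\ref{decay}),
\[
\int|w|\lesssim\int|\chi^n-\chi^{n-1}|^2\lesssim\int\big(|w|^2+|u^n-\chi^n|^2+|u-\chi^{n-1}|^2\big)\lesssim\eps .
\]
We conclude that
\[
T_2-\frac1\eps\int|w|^2_\sigma\le\frac h\eps\int\frac14|\zeta|_\sigma^2+Ch\eps .
\]

\medskip\noindent
\textbf{Step 2:} \textit{Term $T_4$.}
The Lipschitz functions $\vartheta_k$ and $\bar\chi_k\vartheta_k=\min\{\vartheta_k,0\}$ are transported by $B$. Therefore
\[
\frac d{dt}\int(\Psi_k(u)-c_0\bar\chi_k)\vartheta_k=\int\vartheta_kB\cdot\nabla\Psi_k(u)+\int(\Psi_k(u)-c_0\bar\chi_k)\vartheta_k\dv B .
\]
On $(t_{n-1},t_n)$ both functions vary by $O(h)$, and $B$ has compact support. By (\ref{Psibasic}), the last integral is $O(F^{n-1}+\eps)$. The time average of $\vartheta_kB$ is $\vartheta_k(t_n)B^n+O(\delta)$. Hence
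\[
T_4\le h\sum_k\int\vartheta_k(t_n)B^n\cdot\nabla\Psi_k(u)+Ch(F^{n-1}+\delta).
\]

\medskip\noindent
\textbf{Step 3:} \textit{Two integrations by parts.}
In the rest of the proof, $B$ and $\xi_k$ stand for $B^n$ and $\xi_k^n$. The field
\[
W_k=(B\cdot\nabla)\xi_k+\xi_k\dv B-(\nabla B)\xi_k-B\dv\xi_k
\]
is the divergence of the antisymmetric matrix $\xi_k\otimes B-B\otimes\xi_k$. It is thus divergence free, and $\int W_k\cdot\nabla\Psi_k(u)=0$. Also, with $v_k=G(u_k)$, we have $\int|\Psi_k(u)-v_k|\lesssim\eps$, and so
\[
\int\dv B\ \xi_k\cdot\nabla\Psi_k(u)=\int\dv B\ \xi_k\cdot\nabla v_k+O(\eps\Lambda).
\]
We add $h\sum_k\int W_k\cdot\nabla\Psi_k(u)$ to the sum of the four terms and use the last identity. This gives
\[
\cH^n-\cH^{n-1}\le\frac h\eps\int(U_1+U_2)+Ch(F^{n-1}+\delta+\eps\Lambda),
\]
where
\begin{align*}
U_1&=\dv B\,\Big(\sigma(u,u)+\eps\sum_k\xi_k\cdot\nabla v_k\Big),\\
U_2&=\eps^2(B\otimes B-2\nabla B):\langle\nabla u,\nabla u\rangle_\sigma+\tfrac14|\zeta|_\sigma^2\\
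&\qquad+\eps\sum_k\big(\dot\xi_k+(B\cdot\nabla)\xi_k-b_kB-(\nabla B)\xi_k\big)\cdot\nabla\Psi_k(u).
\end{align*}

\medskip\noindent
\textbf{Step 4:} \textit{Pointwise estimates.}
We use the notation of Section \ref{sec:red} for $\chi^{n-1}$, with $r=\eps$ and the fields $\xi_k(t_{n-1})$. We abbreviate $I=I(s)$ and $\Theta=\Theta_\eps$. By (\ref{gradv}) and $|\xi_k^n-\xi_k(t_{n-1})|\lesssim\delta$, the computation that gave (\ref{dens}) yields $|U_1|\lesssim\eps(D+\delta\mu)$.

Let $\hat u=se_i+(1-s)e_j$, so that $|u-\hat u|\lesssim\Theta$. Every point of the segment $[u,\hat u]$ has two components that are at least $s$. Thus $|\Psi''|\lesssim s^{-1/4}$ on this segment, while $I\lesssim s^{3/4}$. Hence $I\,|\Psi'(u)-\Psi'(\hat u)|\lesssim\Theta$. From (\ref{two}) and Lemma \ref{lem:Psi} we obtain, up to errors $O(\Theta)$,
\begin{gather*}
\eps\nabla\Psi(u)=-4I^2(e_i-e_j)\otimes\nu,\qquad\eps^2\langle\nabla u,\nabla u\rangle_\sigma=2\sigma_{ij}I^2\,\nu\otimes\nu,\\
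|\zeta|_\sigma^2=8\sigma_{ij}I^2b_{ij}^2 .
\end{gather*}
The last formula uses that $\Psi'\otimes\Psi'$ is Lipschitz.

Write $\xi=\xi_{ij}^n$ and $\xi'=\dot\xi_{ij}+(B\cdot\nabla)\xi$. Then $U_2=\sigma_{ij}I^2U+O(\Theta)$, with
\begin{align*}
U&=2(B\cdot\nu)^2-4\nu\cdot(\nabla B)\nu+2b_{ij}^2-4\nu\cdot\big(\xi'-b_{ij}B-(\nabla B)\xi\big)\\
&=2(B\cdot\nu+b_{ij})^2-4(\nu-\xi)\cdot(\nabla B)(\nu-\xi)-4(\nu-\xi)\cdot\big(\xi'+(\nabla B)^T\xi\big)-4\,\xi\cdot\xi' .
\end{align*}
Lemma \ref{lem:moll} and Young's inequality give
\[
|U|\lesssim|\nu-\xi_{ij}(t_{n-1})|^2+1-|\xi_{ij}(t_{n-1})|^2+\delta .
\]
Since $I^2\lesssim\eps\mu$, (\ref{tilt}) yields $|U_2|\lesssim\eps(D+\delta\mu)$. As $\int\mu\lesssim1$, we conclude that $\eps^{-1}\int(U_1+U_2)\le C(\cD^{n-1}+\delta)$. This proves the lemma.
\end{proof}

\section{End of the proof of the error estimate (Theorem \ref{thm:main})}\label{sec:end}

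If $\nabla B$ is uniformly Lipschitz, take $\delta=\eps$; then $\Lambda\le C$. Otherwise take $\delta=\sqrt\eps$; then $\Lambda\le C/\delta$. In both cases $\delta+\eps\Lambda\lesssim h^\alpha$.

By Theorem \ref{thm:cal}, there is a constant $C_*$ such that
\[
a_n:=\cE^n+C_*\eps\ \ge\ \big|E_\eps(\chi^n)-L(\chi^n,t_n)\big|+F^n+\eps .
\]
Corollary \ref{cor:coer} then gives $\cD^n+F^n\lesssim a_n$. Summing the inequality of Lemma \ref{lem:rel}, we obtain
\[
a_m\le(\cE^0)_++Ch^\alpha+Ch\sum_{n=0}^{m-1}a_n\qquad\text{for }t_m\le T .
\]
The discrete Gronwall lemma yields $a_m\lesssim(\cE^0)_++h^\alpha$. This bounds $|\cE^m|$, $F^m$ and $|E_\eps(\chi^m)-L(\chi^m,t_m)|$. In particular all three are at most $C$.

By Definition \ref{def:cal}(d), $\|\chi^m-\bar\chi(t_m)\|_{L^1}\lesssim s+F^m/s$ for $0<s\le1$. Optimizing in $s$ gives $\|\chi^m-\bar\chi(t_m)\|_{L^1}^2\lesssim F^m$. Finally,
\[
|L(\chi^m,t_m)-c_0P(\bar\chi(t_m))|=|L(\chi^m,t_m)-L(\bar\chi(t_m),t_m)|\lesssim\|\chi^m-\bar\chi(t_m)\|_{L^1}.
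\]
This proves (\ref{main}). \qed

\section{Appendix: Auxiliary lemmas}\label{sec:app}

Let $\Phi$ be the standard normal distribution function. On $(0,1)$ let $I=\Phi'\circ\Phi^{-1}$ and $g(s)=2s(1-s)/I(s)$. Both functions are extended by zero at the endpoints. The gradient bound below is classical \cite{BL}.

\begin{Lemma}[The Gaussian profile]\label{lem:gauss}\
\begin{itemize}
\item[(1)] If $u=\gamma_r*1_A$ for a measurable set $A$, then $r|\nabla u|\le I(u)$.
\item[(2)] The functions $I$ and $g$ are symmetric about $1/2$, and $I$ is concave. With $\tilde s=s(1-s)$,
\[
\tilde s\lesssim I\lesssim\tilde s^{3/4},\qquad|I'|\lesssim\tilde s^{-1/4},\qquad|g'|\lesssim1/I,\qquad4\int_0^1I=\int_0^1g=c_0 .
\]
\end{itemize}
\end{Lemma}

\begin{proof}
For a unit vector $\omega$ we have $r\,\omega\cdot\nabla u(x)=\int(\omega\cdot z)1_A(x+rz)\gamma_1(z)\,dz$. Among sets of Gaussian measure $u(x)$, this integral is largest for a half-space with inner normal $\omega$, where it equals $I(u(x))$. This proves (1).

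The concavity and the bounds on $I$ and $I'$ follow from $I'=-\Phi^{-1}$ and $|\Phi^{-1}(s)|\lesssim\sqrt{\log(1/\tilde s)}$. Concavity gives $\tilde s|I'|\le I$, whence the bound on $g'$. The two integrals are $4\int_\R(\Phi')^2$ and $2\int_\R\Phi(1-\Phi)$, and both equal $2/\sqrt\pi$.
\end{proof}

Let $\Delta$ be the simplex with vertices $e_1,\dots,e_N$, and let $\tau(u)=1-\max_ku_k$. Derivatives on $\Delta$ are taken in the directions of $\mathbb V$.

\begin{Lemma}[A phase indicator]\label{lem:Psi}
There is $\Psi\in C^1(\Delta;\R^N)$, of class $C^2$ away from the vertices, with the following properties.
\begin{itemize}
\item[(1)] $\Psi(e_k)=c_0e_k$, $|\Psi'|\lesssim\tau^{3/4}$ and $|\Psi''|\lesssim\tau^{-1/4}$.
\item[(2)] For $\hat u=se_i+(1-s)e_j$ and $a\in\mathbb V$,
\[
\Psi'(\hat u)a=\frac{2I(s)}{\sigma_{ij}}\langle a,e_i-e_j\rangle_\sigma\,(e_i-e_j).
\]
\item[(3)] The map $\Psi'\otimes\Psi'$ is Lipschitz. For $u,u+w\in\Delta$,
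\[
|\Psi(u+w)-\Psi(u)-\Psi'(u)w|\lesssim\min\{|w|^{7/4},\ |w|^2\tau(u)^{-1/4}\}.
\]
\end{itemize}
\end{Lemma}

\begin{proof}
Let $\psi(s)=4\int_0^sI$, so that $\psi(s)+\psi(1-s)=c_0$. Define
\[
\ell_{ij}(u)=\frac{\langle u-e_j,e_i-e_j\rangle_\sigma}{2\sigma_{ij}}=1-\ell_{ji}(u),\qquad\omega_{ij}(u)=\frac{(u_iu_j)^2}{\sum_{k<l}(u_ku_l)^2}.
\]
Away from the vertices, set
\[
\Psi=\sum_{i<j}\omega_{ij}\,\big(\psi(\ell_{ij})e_i+\psi(\ell_{ji})e_j\big),
\]
and put $\Psi(e_k)=c_0e_k$.

We have $\ell_{ij}(e_i)=1$ and $\ell_{ij}(e_j)=0$. For $k\ne i,j$, the strict triangle inequality gives
\[
\ell_{ij}(e_k)=\frac{\sigma_{ij}+\sigma_{jk}-\sigma_{ik}}{2\sigma_{ij}}\in(0,1).
\]
So $0<\ell_{ij}<1$ on $\Delta\setminus\{e_i,e_j\}$, and $\Psi$ is smooth away from the vertices.

Near $e_k$, the denominator of $\omega_{ij}$ is comparable to $\tau^2$, and $\ell_{lk}$ is comparable to $\tau$ for $l\ne k$. Consider derivatives of order $m\le2$. Those of $\omega_{kl}$ are $O(\tau^{-m})$, and those of $\psi(\ell_{lk})$ are $O(\tau^{7/4-m})$ by Lemma \ref{lem:gauss}. If $k\notin\{i,j\}$, those of $\omega_{ij}$ are $O(\tau^{2-m})$, and $\psi(\ell_{ij})$ is smooth near $e_k$. Since $\sum\omega_{ij}=1$, the derivatives of order $m$ of $\Psi-c_0e_k$ are $O(\tau^{7/4-m})$. This proves (1) and $\Psi\in C^1$.

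On the open edge between $e_i$ and $e_j$, the other weights vanish to second order, and $\ell_{ij}(\hat u)=s$. This gives (2).

By (1), $|\Psi'||\Psi''|$ is bounded, so $\Psi'\otimes\Psi'$ is Lipschitz. For the Taylor estimate, use the bound on $\Psi''$ if $|w|\le\tau(u)/2$. Otherwise $\tau\lesssim|w|$ on the segment $[u,u+w]$, and the bound on $\Psi'$ gives a remainder $O(|w|^{7/4})$. In each case the bound obtained is, up to a constant, the smaller of the two in (3).
\end{proof}

\begin{Lemma}[Discrete relations satisfied by the strong solution]\label{lem:moll}
With the notation (\ref{tests}), let $\xi=\xi_{ij}^n$ and $\xi'=\dot\xi^n_{ij}+(B^n\cdot\nabla)\xi$. Then $|\xi-\xi_{ij}(t_{n-1})|\lesssim\delta$ and, pointwise,
\[
|\xi'+(\nabla B^n)^T\xi|^2+|B^n\cdot\xi+b^n_{ij}|^2+|\xi\cdot\xi'|\lesssim1-|\xi_{ij}(t_{n-1})|^2+\delta .
\]
\end{Lemma}

\begin{proof}
Fix $x$, and let $m$ denote the right side at $x$. For $|y-x|\le3\delta$ and $t\in[t_{n-1},t_n]$, we have $\xi_{ij}(y,t)=\xi(x)+O(\delta)$. By Definition \ref{def:cal}(a),
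\[
d_{ij}(y,t)^2\lesssim1-|\xi_{ij}(y,t)|^2\lesssim m .
\]
In particular $|\vartheta_i(x,t_n)|^2+|\vartheta_j(x,t_n)|^2\lesssim m$.

We average the expressions in Definition \ref{def:cal}(b) over this set of $(y,t)$, with the weight $\varphi_\delta(x-y)/h$. The averages of $\partial_t\xi_{ij}$, $B$ and $\nabla B$ are exactly $\dot\xi_{ij}^n$, $B^n$ and $\nabla B^n$. The undifferentiated factors $\xi_{ij}(y,t)$ may be replaced by $\xi(x)$, with an error $O(\delta)$. In the term $(B\cdot\nabla)\xi_{ij}$, the factor $B(y,t)$ may be replaced by $(\varphi_\delta*B(t))(x)$, with the same error. Finally,
\[
\nabla\varphi_\delta*\xi_{ij}(t)=\nabla\xi+O(h/\delta),\qquad h/\delta\le\delta .
\]
So the three averages equal $\xi'+(\nabla B^n)^T\xi$, $B^n\cdot\xi+\dv\xi$ and $\xi\cdot\xi'$, up to $O(\delta)$. The first two are therefore $O(\sqrt m)$ and the third is $O(m)$.
\end{proof}

\end{document}
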